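\documentclass[12pt]{article}
\usepackage{a4,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\PL}{\Pi^{\mathrm l}}
\newcommand{\PM}{\Pi^{\mathrm m}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rems}[thm]{Remarks}

\begin{document}
\title{Localization on a quantum graph with an arbitrary distribution of the edge potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the cubic-lattice quantum graph with independent, identically distributed potentials on the edges. For every dimension and every compactly supported distribution other than a point mass, Bernoulli distributions included, we prove three statements near the bottom of the spectrum: Anderson localization, exponential decay of the averaged eigenfunction correlator, and H\"older continuity of the integrated density of states. The proof applies also to the Anderson model on $\Z^d$.
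\end{abstract}

\section{Introduction}

Localization in more than one dimension is usually proved by multiscale analysis \cite{FS83,DK89} or by the fractional moment method \cite{AM93}. In their classical form both exclude resonances by averaging over individual random variables, and so they need some regularity of the distribution. A binary alloy has none. In dimension one, transfer matrices overcome this difficulty \cite{CKM87,DSS02}. In higher dimensions it was overcome first in the continuum \cite{BK05,GK13}, then on $\Z^2$ \cite{DS20} and $\Z^3$ \cite{LZ22}, and recently on $\Z^d$ for all $d$ by Li, Liu and Zhang \cite{LLZ26}. These works rest on quantitative unique continuation and give probability estimates that are polynomial in the length scale. Accordingly, the dynamical statement in \cite{LLZ26} bounds the expectation of a power of each spatial moment, and the power shrinks as the order of the moment grows.

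For the cubic-lattice quantum graph, Exner, Helm and Stollmann \cite{EHS07} proved localization near the bottom of the spectrum. They assumed that the distribution is H\"older continuous, has an interval as its support, and has a thin tail at the lower endpoint. Sabri \cite{Sa14} removed the tail condition. The Wegner estimates of \cite{GHV08} allow log-H\"older continuous distributions. More general graphs were treated in \cite{Sch12}, and other kinds of disorder in \cite{KP08,KP09}. All these results require a continuous distribution. The lattice theorems above do not cover the graph, whose vertex equation has random off-diagonal entries.

Here we remove every regularity assumption and strengthen the conclusion to exponential decay in expectation. For singular distributions in dimension $d\ge2$, this conclusion appears to be new for the lattice model as well.

Let $d\ge1$. The graph $\Gamma$ has vertex set $\Z^d$, and its edges are the unit segments joining nearest neighbours. On $L_2(\Gamma)=\bigoplus_e L_2(0,1)$ let $H(\om)$ be the operator associated with the form
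\[
\mathfrak h_\om(f,f)=\sum_e\int_0^1\big(|f_e'|^2+\om_e|f_e|^2\big)\,dt ,
\]
defined on those $f\in\bigoplus_eW_2^1(0,1)$ which are continuous at the vertices. It acts as $-f_e''+\om_ef_e$ with Kirchhoff vertex conditions. The $\om_e$ are independent with common law $\mu$. Our only assumption is that
\begin{equation}\label{mu}
\operatorname{supp}\mu\ \text{ is compact and contains at least two points.}
\end{equation}
Let $q_-<q_+$ be the smallest and the largest point of the support. By the usual Weyl sequence argument, $\sigma(H(\om))=[q_-,\infty)$ almost surely. We write $P_J$ for the spectral projections of $H(\om)$, $\|\cdot\|_1$ for the trace norm, and $|\cdot|$ for the maximum norm on $\R^d$. For $z\in\Z^d$, $\chi_z$ is the indicator function of the $d$ edges that leave $z$ in the positive coordinate directions.

\section{The results and the idea behind them}

Under assumption \eqref{mu} there are $\ep,\gamma,\alpha>0$ and $C<\infty$, depending only on $d$ and $\mu$, such that the following three theorems hold with $I=[q_-,q_-+\ep]$.

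\begin{thm}[Spectral localization]\label{T1}
Almost surely the spectrum of $H(\om)$ in $I$ is pure point, and every eigenfunction $\varphi$ with eigenvalue in $I$ satisfies $\|\chi_z\varphi\|\le C_\varphi e^{-\gamma|z|}$ for all $z\in\Z^d$.
\end{thm}

\begin{thm}[Exponential dynamical localization]\label{T2}
For all $z,z'\in\Z^d$,
\[
\EE\Big\{\sup_{|f|\le1}\big\|\chi_z\,f(H(\om))P_I\,\chi_{z'}\big\|_1\Big\}\le Ce^{-\gamma|z-z'|},
\]
where the supremum is over Borel functions. In particular,
\[
\EE\Big\{\sup_{t\in\R}\big\|e^{\gamma|\cdot|/2}\,e^{-\ii tH(\om)}P_I\,\chi_0\big\|\Big\}<\infty .
\]
\end{thm}

\begin{thm}[H\"older continuity]\label{T3}
The density of states measure $\mathcal N(J)=\EE\tr(\chi_0P_J\chi_0)$ satisfies $\mathcal N(J)\le C|J|^\alpha$ for every interval $J\subset I$.
\end{thm}

The same proof covers the Anderson model $h(\om)$ on $\ell^2(\Z^d)$, given by $(h(\om)u)(z)=\sum_{z'\sim z}(u(z)-u(z'))+\om_zu(z)$ with independent $\om_z$ of law $\mu$. Here $z'\sim z$ means that $z,z'$ are nearest neighbours.

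\begin{thm}[The lattice model]\label{T4}
Under assumption \eqref{mu}, Theorems \ref{T1}--\ref{T3} hold for $h(\om)$, with $\chi_z$ the indicator function of $\{z\}$.
\end{thm}

We work with solutions of the vertex equation and show that, with probability $1-e^{-\mathrm{const}\cdot L}$, every solution grows exponentially from the centre of a cube of size $L$ towards its boundary. At the initial scales this follows from a random walk estimate.

The first new ingredient is a Wegner-type estimate at a single, fixed scale. It says that a solution is unlikely to be much larger on a given block than on the boundary of a surrounding region, whatever that region and the potential away from the block may be. The proof resamples one edge at a time. This shows that the mean number of strong resonances is controlled by the mean number of weak ones. Consequently a definite fraction of the resonances is lost in each layer around the block.

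The second new ingredient is the induction step. A solution that fails to grow must have peaks, and the total descent from these peaks is proportional to the missing growth. On each descent we find, at regularly spaced heights, blocks on which the unlikely event occurs. The blocks can be ordered so that the probabilities multiply. The only form of unique continuation needed is the elementary cone property. The idea of relying on this property alone, together with a count of resonant eigenvalues, appears in \cite{Im21} for distributions with many atoms at large disorder and in \cite{LSZ26} for a hierarchical model.

\begin{rems}
(a) The exponential form of the bounds in Theorems \ref{T1} and \ref{T2} is optimal. By Lemma \ref{cone}, no eigenfunction with eigenvalue in $I$ decays faster than exponentially.

(b) Theorem \ref{T3} does not extend to the whole spectrum. If $d\ge2$ and $\mu(\{q\})>0$, a unit square whose edges all carry the value $q$ supports the eigenfunction $\sin\pi t$, with $t$ the arc length. Thus $\mathcal N$ has an atom at $q+\pi^2$.

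(c) For the lattice model in dimension one, exponential dynamical localization is due to \cite{GZ20}, and for H\"older continuity see \cite{CKM87}. In higher dimensions the general bound on the integrated density of states is log-H\"older continuity \cite{CS83}. Theorem \ref{T1} for $h(\om)$ is the result of \cite{DS20,LZ22,LLZ26}, of which we obtain an independent proof.

(d) We do not treat unbounded distributions, and we make no claim about localization outside $I$. For $d\ge3$ and weak disorder it is expected to fail in part of the spectrum.
\end{rems}

\section{The proofs}

After adding a constant we have $q_-=0$, and we write $q=q_+$. Energies lie in $[0,1]$. The letter $C$ denotes constants that depend only on $d$ and $\mu$. For $S\subset\Z^d$, $\|u\|_S$ is the $\ell^2$-norm over $S$, $1_S$ is the corresponding projection, and $A_S$ is the restriction of a matrix $A$ to $\R^S$.

\subsection{The vertex equation and the cone property}

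We use the standard reduction to the vertices, cf.\ \cite{Ex97,KP08}. Let $s>-\pi^2$ and let $f$ solve $-f''+sf=0$ on $[0,1]$, with $v=(f(0),f(1))$. Then $(-f'(0),f'(1))=M(s)v$, where
\[
M(s)=\frac{\sqrt s}{\sinh\sqrt s}\begin{pmatrix}\cosh\sqrt s&-1\\-1&\cosh\sqrt s\end{pmatrix},
\qquad \langle v,M'(s)v\rangle=\int_0^1f^2\,dt .
\]
Let $M_e$ be this matrix acting on the endpoints of $e$, and put $A(E)=\sum_eM_e(\om_e-E)$. If $\varphi$ solves $H\varphi=E\varphi$ around a vertex, its vertex values $u$ satisfy $A(E)u=0$ at that vertex. On each edge, $\varphi$ is determined by its two endpoint values and is bounded by $C$ times their maximum modulus. For the lattice model we put $A(E)=h(\om)-E$.

To treat both models together, we call the objects that carry the random variables \emph{cells}. They are the pairs of neighbouring sites for the graph, and the single sites for the lattice model. There are constants $K\ge1$ and $\kappa>0$ such that $A=A(E)$ has the following properties.
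\begin{itemize}
\item[(A1)] $A$ is real symmetric, and $A(z,z')=0$ unless $z=z'$ or $z\sim z'$. All entries have modulus at most $K$, and $|A(z,z')|\ge1/K$ for $z\sim z'$.
\item[(A2)] $A(E)=A_0+\sum_cM_c(\om_c-E)$, where $A_0$ is deterministic, $M_c$ acts on $\R^c$, and $1/K\le M_c'(s)\le K$ for $s\in[-1,q]$.
\item[(A3)] At $E=0$ we have $|A(z,z')|\le1$ for $z\sim z'$, and $A(z,z)\ge2d+\kappa\xi_z$. Here $\xi_z$ is the indicator of $\{\om_{c(z)}\ge q/2\}$, with $c(z)=\{z,z+e_1\}$ for the graph and $c(z)=\{z\}$ for the lattice model.
\end{itemize}
For the graph, (A3) holds because $\sqrt s/\sinh\sqrt s\le1$ for $s\ge0$, while $\sqrt s\coth\sqrt s$ increases strictly from the value $1$. The $\xi_z$ are independent and identically distributed, and $\PP\{\xi_z=1\}>0$. Until Section \ref{final} we use only these properties.

Let $b\in4\mathbb N$, to be fixed later in terms of $d$ and $\mu$. We divide $\Z^d$ into the \emph{blocks} $Q_x=bx+\{0,\dots,b-1\}^d$, $x\in\Z^d$, and write
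\begin{gather*}
[u]_x=\max_{Q_x}|u|,\qquad Q(S)=\bigcup_{x\in S}Q_x,\\
\La_r(x)=\{y\in\Z^d:|y-x|\le r\},\qquad V_r(x)=Q(\La_r(x)).
\end{gather*}
The following is a block version of the cone property, cf.\ \cite{LZ22,LSZ26}.

\begin{lem}\label{cone}
If $Au=0$ on $V_1(x)$, there is $y\in\La_1(x)$ with $y_1=x_1+1$ and $[u]_y\ge(2dK^2)^{-b}[u]_x$.
\end{lem}

\begin{proof}
The equation at $z+e_1$ shows that $|u(z')|\ge|u(z)|/(2dK^2)$ for some $z'\ne z$ which is equal to $z+e_1$ or a neighbour of it. Passing from $z$ to $z'$ raises the first coordinate by $1$ or $2$ and changes the others by at most $1$. Start at a maximum point of $|u|$ in $Q_x$, and stop on entering the next layer of blocks. This takes at most $b$ steps.
\end{proof}

For a cube $V$, let $V^\circ$ be the set of sites all of whose neighbours lie in $V$. A \emph{solution in $V$} is a function $u:V\to\R$ with $A(E)u=0$ on $V^\circ$. The quantity to be estimated is
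\[
\Theta_r(x,E)=\max\big\{[u]_x:\ u\text{ is a solution in }V_r(x),\ \|u\|_\infty\le1\big\}.
\]
It is at most $1$ and nonincreasing in $r$. It depends only on the cells contained in $V_r(x)$, and its law does not depend on $x$.

\begin{lem}\label{shift}
Let $V=V_r(x)$, $r\ge1$. Then $\Theta_r(x,E)\le\Theta_r(x,E')+C\varrho|E-E'|$. Here one may take $\varrho=e^{Cbr}$, and also $\varrho=|V|^{1/2}\|A_{V^\circ}(E')^{-1}\|$ if this inverse exists.
\end{lem}

\begin{proof}
For either choice and any $f$ on $V^\circ$, there is $v$ on $V$ with $A(E')v=f$ on $V^\circ$ and $\|v\|_\infty\le\varrho\|f\|_\infty$. For the second choice this is clear. For the first, put $v=0$ on the first two layers of $V$ in direction $e_1$ and on the faces parallel to $e_1$. Then solve the equation at $z\in V^\circ$ for $v(z+e_1)$, layer by layer.

Now let $u$ be a solution at energy $E$ with $\|u\|_\infty\le1$, and take $f=A(E')u$. By (A2), $\|f\|_\infty\le C|E-E'|$. Since $u-v$ is a solution at energy $E'$, we get $[u]_x\le\Theta_r(x,E')+2\|v\|_\infty$.
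\end{proof}

The same argument shows that $\Theta_r$ is continuous in $(\om,E)$.

\subsection{The initial length scale estimate}

\begin{lem}\label{walk}
There is $m=m(d,\mu)>0$ with the following property. For $z\in\Z^d$ and integers $\rho\ge1$ there are random variables $\sigma_\rho(z)\ge0$, depending only on cells contained in $\La_\rho(z)$, such that $\EE\,\sigma_\rho(z)\le e^{-2m\rho}$ and, for all $u$ and $E$,
\[
|u(z)|\le\big(\sigma_\rho(z)+CE\rho^2\big)\max_{|y-z|\le\rho}|u(y)|
+\rho^2\max_{|y-z|<\rho,\ u(y)\ne0}|(A(E)u)(y)| .
\]
\end{lem}

\begin{proof}
Put $\theta_y=2d/(2d+\kappa\xi_y)$ and define $m$ by $\EE\,\theta_y=e^{-2m}$. By (A3),
\[
|u(y)|\le\frac{\theta_y}{2d}\sum_{y'\sim y}|u(y')|+\frac1{2d}\,|(A(0)u)(y)|\,1_{\{u(y)\ne0\}} .
\]
Let $(\mathsf w_n)$ be simple random walk started at $z$, with expectation $\mathbf E$, and let $T$ be the first time at which $|\mathsf w_n-z|=\rho$. Then $\mathbf ET\le d\rho^2$. Iterate the last inequality up to time $T$, and use $\|A(0)-A(E)\|_{\ell^\infty\to\ell^\infty}\le CE$. This gives the claim with $\sigma_\rho(z)=\mathbf E\prod_{n<T}\theta_{\mathsf w_n}$. The walk visits at least $\rho$ distinct sites before time $T$, so $\EE\,\sigma_\rho(z)\le e^{-2m\rho}$.
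\end{proof}

For a fixed energy $E$ we put
\[
\la_0=mb/4,\qquad p(r,\la)=\PP\big\{\Theta_r(0,E)\ge e^{-\la r}\big\}.
\]
Note that $p(r,\la)$ is nondecreasing in $\la$.

\begin{thm}[Initial length scale estimate]\label{ILS}
Let $b$ be sufficiently large. For every $L_0$ there is $\ep>0$ such that $p(r,2\la_0)\le e^{-mbr}$ for $1\le r\le L_0$ and $E\in[0,2\ep]$.
\end{thm}

\begin{proof}
Lemma \ref{walk} with $\rho=br$ gives $\Theta_r(0,E)\le\max_{z\in Q_0}\sigma_{br}(z)+CE(br)^2$. For small $\ep$ the last term is at most $\frac12e^{-mbr/2}$ whenever $r\le L_0$. Markov's inequality then yields $p(r,2\la_0)\le2b^de^{-3mbr/2}$.
\end{proof}

\subsection{A Wegner estimate uniform in the surroundings}

Let $\hat Q_x$ be the set of sites within distance $b/2$ of $Q_x$. These cubes are disjoint for $|x-y|\ge2$, and $\hat Q_x$ together with its neighbours lies in $V_1(x)$. For a finite set $U\subset\Z^d$, let $\partial U$ consist of both endpoints of all edges that join $U$ to its complement. Consider the event
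\[
\mathcal T(x,U)=\big\{\text{there is a real $u$ with $A(E)u=0$ on $U$ and }[u]_x>b\,\|u\|_{\partial U}\big\}.
\]
It is $\sigma$-compact, hence measurable, and it depends only on the cells that meet $U$.

\begin{thm}[Wegner estimate]\label{Weg}
Let $b$ be sufficiently large, $E\in[0,1/b]$, and $U\supset\hat Q_x$. Fix arbitrarily the variables of all cells not contained in $\hat Q_x$. Then the probability of $\mathcal T(x,U)$ with respect to the remaining variables is at most $1/b$.
\end{thm}

\begin{proof}
In this proof $\PP$ and $\EE$ refer to the remaining variables. The symbol $o$ stands for a quantity that is $O(b^{-n})$ for every $n$, with constants depending only on $n$, $d$ and $\mu$.

\emph{Step 1: boundary conditions.} Let $Z=\partial U\setminus U$. For $t\in\mathbb C$ let $F_t$ be the symmetric matrix on $U\cup Z$ which agrees with $A$ in all rows and columns indexed by $U$, and whose $Z\times Z$ block is $t$ times the identity.

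If $\im t>0$, then $F_t$ is invertible. Indeed, $F_tv=0$ implies $\im t\,\|v\|_Z^2=0$. If $v\ne0$, take $z\in U$ with $v(z)\ne0$ and $z_1$ maximal. Then $(F_tv)(z+e_1)=A(z+e_1,z)v(z)\neq0$, a contradiction. So $\det F_t$ is a nonzero polynomial in $t$. By Fubini's theorem, for almost every real $t$ the inverse $G=F_t^{-1}$ exists almost surely. In Steps 2--4 we fix such a $t$ and prove that
\begin{equation}\label{real}
\PP\Big\{\max_{z\in Q_x}|G(z,z)|>3\rho^2\Big\}=o,\qquad\text{where }\rho=\lceil\log^2b\rceil .
\end{equation}

\emph{Step 2: decay from layer to layer.} For $0\le j\le J=\lfloor b/(4\rho^2)\rfloor$ let $B_j$ be the set of sites within distance $b/4-j\rho^2$ of $Q_x$, and put $B=B_0$. Call $\om$ \emph{regular} if $G$ exists and $\sigma_\rho(z)\le1/4$ for all $z\in B$. These $\sigma_\rho(z)$ involve only cells contained in $\hat Q_x$, so $\om$ is regular with probability $1-o$. For large $b$ we also have $CE\rho^2\le1/4$ in Lemma \ref{walk}.

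Let $\om$ be regular. Applied to functions supported in $B$, Lemma \ref{walk} shows that $\|A_B^{-1}\|_{\ell^\infty\to\ell^\infty}\le2\rho^2$ at all energies in $[0,E]$. By symmetry the same bound holds in $\ell^2$. Moreover $A_B(0)\ge0$ by (A3). Hence $G^0=A_B(E)^{-1}$ satisfies
\begin{equation}\label{G0}
0<G^0\le2\rho^2 .
\end{equation}
We extend $G^0$ by zero. If $Au=0$ on $B$, then $\rho$ applications of Lemma \ref{walk} give
\[
\|u\|_{B_{j+1}}\le\tau^3\|u\|_{B_j},\qquad\text{where }\tau^3:=|B|^{1/2}2^{-\rho},\quad\tau=o .
\]

Let $Y_j$ be the restriction of the real symmetric matrix $G-G^0$ to $\R^{B_j}$. If $v$ is supported in $B$, then $u=(G-G^0)v$ satisfies $Au=0$ on $B$. Therefore
\begin{equation}\label{contr}
\|Y_{j+1}v\|\le\tau^3\|Y_jv\|\qquad(v\in\R^{B_{j+1}}).
\end{equation}
Call an eigenvalue \emph{large} if its modulus exceeds $1/\tau$, \emph{moderate} if its modulus lies in $[\tau,1/\tau]$, and \emph{small} otherwise. Let $\PL_j$ and $\PM_j$ be the spectral projections of $Y_j$ for the large and the moderate eigenvalues. For irregular $\om$ we set both equal to zero. Put $n_j=\tr\PL_j+\tr\PM_j$. By \eqref{contr} and the min-max principle,
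\begin{equation}\label{mono}
n_{j+1}\le\tr\PL_j .
\end{equation}

\emph{Step 3: changing one variable.} Fix $j$ and a cell $c\subset B_j$. Let $\om,\om'$ be regular, differ only at $c$, and satisfy $|\om_c-\om'_c|\ge q/3$. Primes refer to $\om'$. We claim that $\beta=\|1_c\PL_j\|$ and $\beta'=\|1_c(\PM_j)'\|$ satisfy
\begin{equation}\label{flip}
\beta^2\le C\rho^8\beta'^2+C\rho^6\tau .
\end{equation}

The matrix $\Xi=F_t'-F_t=A'-A$ acts on $\R^c$. By (A2), either $\Xi$ or $-\Xi$ lies between $1/C$ and $C$ there. We may assume $\beta>0$. Choose a unit vector $v$ in the range of $\PL_j$ with $\|v\|_c=\beta$, and write $v=Y_j\phi$ with $\phi\in\R^{B_j}$, $\|\phi\|\le\tau$. Put $u=G\phi$ and $\psi=F_t'u=\phi+\Xi u$. Then $\psi\in\R^{B_j}$, and by \eqref{G0}
\[
1_{B_j}u=v+O(\rho^2\tau),\qquad\psi=\Xi v+O(\rho^2\tau),\qquad
Y_j'\psi=1_{B_j}\big(u-(G^0)'\psi\big),
\]
with errors measured in the $\ell^2$-norm. In particular $\|\psi\|\le C$ and $\|Y_j'\psi\|\le C\rho^2$.

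Let $g,g'$ be the restrictions of $G^0,(G^0)'$ to $\R^c$. Then
\[
\langle\psi,Y_j'\psi\rangle=\big\langle1_cv,(\Xi-\Xi g'\Xi)1_cv\big\rangle+O(\rho^4\tau).
\]
If $\Xi<0$, then $\Xi-\Xi g'\Xi\le\Xi\le-1/C$. If $\Xi>0$, the resolvent identity $g-g'=g\,\Xi g'$ gives $\Xi-\Xi g'\Xi=(\Xi^{-1}+g)^{-1}\ge1/(C\rho^2)$. In both cases
\begin{equation}\label{lower}
|\langle\psi,Y_j'\psi\rangle|\ge\beta^2/(C\rho^2)-C\rho^4\tau .
\end{equation}

On the other hand, expand $\langle\psi,Y_j'\psi\rangle$ in eigenvectors of $Y_j'$. The small eigenvalues contribute at most $\tau\|\psi\|^2$ in modulus, and the large ones at most $\tau\|Y_j'\psi\|^2$. The moderate ones contribute at most
\[
\|(\PM_j)'\psi\|\,\|Y_j'\psi\|\le C\rho^2(\beta\beta'+\rho^2\tau).
\]
Comparison with \eqref{lower} gives $\beta^2\le C\rho^4\beta\beta'+C\rho^6\tau$, and \eqref{flip} follows.

\emph{Step 4: counting resonances.} Let $\om'$ arise from $\om$ by resampling $\om_c$ independently. Then $\om'$ has the same law as $\om$. Since $0,q\in\operatorname{supp}\mu$, the conditional probability of $|\om_c'-\om_c|\ge q/3$ given $\om$ is at least $1/C$. So \eqref{flip} implies
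\[
\EE\|1_c\PL_j\|^2\le C\rho^8\,\EE\|1_c\PM_j\|^2+o .
\]
We sum over the cells $c\subset B_j$. Each has at most two sites, and each site of $B_j$ lies in at least one and at most $2d$ of them. Hence $\EE\tr\PL_j\le C\rho^8\,\EE\tr\PM_j+o$. Together with \eqref{mono} this yields
\[
\EE\,n_{j+1}\le\Big(1-\frac1{1+C\rho^8}\Big)\EE\,n_j+o .
\]
As $n_0\le|B|$ and $J\rho^{-8}\ge\sqrt b$ for large $b$, we obtain $\EE\,n_J=o$. So with probability $1-o$ the configuration is regular and $\|Y_J\|<\tau$. In view of \eqref{G0} and $Q_x\subset B_J$, this proves \eqref{real}.

\emph{Step 5: averaging over $t$.} This is a variant of the classical argument of Boole and Loomis, cf.\ \cite{AW15}. Suppose that $\mathcal T(x,U)$ occurs, with a function $u$, and let $z\in Q_x$ satisfy $|u(z)|=[u]_x$. The rational function $k(t)=F_t^{-1}(z,z)$ is real on the real axis, and
\[
\im k(t)=-\im t\,\|F_t^{-1}\delta_z\|_Z^2\qquad(\im t>0).
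\]
The vector $F_\ii u$ is supported in $Z$ and has norm at most $C\|u\|_{\partial U}$. Hence $|u(z)|^2\le C|\im k(\ii)|\,\|u\|_{\partial U}^2$, so that $|\im k(\ii)|\ge b^2/C$.

Put $R=3\rho^2$. The function $f=R/(R+\ii k)$ is analytic and bounded in the upper half-plane. Thus $f(\ii)=\int f\,d\mathsf m$ for the Cauchy law $\mathsf m(dt)=dt/(\pi(1+t^2))$. On the real axis $\operatorname{Re}f=R^2/(R^2+k^2)$. Therefore, for large $b$,
\[
\mathsf m\{t:|k(t)|\le R\}\le2|f(\ii)|\le2R/|\im k(\ii)|\le1/2 .
\]
So on $\mathcal T(x,U)$ the event in \eqref{real} occurs for a set of $t$ of $\mathsf m$-measure at least $1/2$. By Fubini's theorem, $\PP(\mathcal T(x,U))=o$.
\end{proof}

\subsection{The induction step}

\begin{thm}[Induction step]\label{ind}
There are $a,\delta,b_0,L_1>0$, depending only on $d$ and $\mu$, with the following property. Let $b\ge b_0$, $E\in[0,1/b]$, $\la\ge\la_0$ and $0<\la'<\la$. Let $L\ge L_1$ be an integer such that $\ell:=(1-\la'/\la)L\ge L^{2/3}$. If
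\begin{equation}\label{hyp}
p(r,\la)\le e^{-a\sqrt r}\qquad\text{for all integers }1\le r\le\sqrt L,
\end{equation}
then $p(L,\la')\le2e^{-\delta\ell}$.
\end{thm}

The proof grows cubes around the peaks of a solution and records how they merge. It resembles the moat-growing method for Steiner trees \cite{GW95}, and Step 5 uses a form of the familiar heavy path decomposition.

\begin{proof}
For $S\subset\Z^d$ write $S^+=\{y:\dist(y,S)\le1\}$. Connectedness refers to steps of maximum norm $1$. We use the constants
\[
\nu=\lceil4m^{-1}\log(2dK^2)\rceil,\qquad s=2\nu+2,
\]
and we fix $\delta\in(0,1/6]$ so small that
\begin{equation}\label{delta}
\sum_{j\ge0}(j+1)\min\{6\delta,2^{1-j}\}\le\frac1{2s}.
\end{equation}
None of these depends on $b$. We take $L_1$ so large that $\delta\ell\ge1$ and $2\le\lceil\sqrt L\rceil\le\ell/4$.

\emph{Step 1: peaks.} Suppose that $\Theta_L(0,E)\ge e^{-\la'L}$. Let $u$ be a solution in $V_L(0)$ with $\|u\|_\infty\le1$ and $[u]_0\ge e^{-\la'L}$. Define the \emph{depth} of $y\in\La_L(0)$ by
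\[
k(y)=\lfloor-\la^{-1}\log[u]_y\rfloor\in\{0,1,\dots,\infty\}.
\]
Then $k(0)\le L-\ell$. By Lemma \ref{cone}, for $|y|\le L-2$,
\begin{equation}\label{kcone}
\text{there is }y'\in\La_1(y)\text{ with }y_1'=y_1+1\text{ and }k(y')\le k(y)+\nu .
\end{equation}
Put $L'=L-\lceil\sqrt L\rceil$ and define subsets of $\Z^d$ by
\begin{align*}
X_0&=\{y:|y|<L',\ k(y)=0\},& S_0&=\{y:|y|\ge L'\}\cup X_0,\\
X_n&=\{y:k(y)\le n\}\setminus S_{n-1}^+,& S_n&=S_{n-1}^+\cup X_n\qquad(n\ge1).
\end{align*}
Thus $S_n\supset\{k\le n\}$, we have $k=n$ on $X_n$, and $S_{n-1}^+=\Z^d$ for $n\ge L'$. The points of $X=\bigcup_nX_n\subset\{|y|<L'\}$ are the \emph{peaks}.

Let $x\in X_n$ and $y\ne x$. Then $k(y)\ge n+1-|x-y|$, since otherwise $y\in S_{n-|x-y|}$ and hence $x\in S_{n-1}^+$. It follows that $k$ is $1$-Lipschitz on $X$, and that $[u]_y\le e^{\la|x-y|}[u]_x$. Consequently
\begin{equation}\label{sing}
\Theta_r(x,E)\ge e^{-\la r}\qquad(x\in X,\ 1\le r\le\sqrt L).
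\end{equation}
The pair $(X,k|_X)$ determines all the sets $S_n$.

\emph{Step 2: the peaks are sparse.} A \emph{label} is a set $X\subset\La_L(0)$ together with a $1$-Lipschitz function $k:X\to\{0,\dots,L\}$. Let $2^J\le\sqrt L<2^{J+1}$. Let $N_j(X)$ be the number of dyadic cubes of side $2^j$ that meet $X$, and put
\[
\|X\|=\max_{0\le j\le J}2^{j/2}N_j(X).
\]
There is $C_0=C_0(d)$ such that at most $e^{C_0v}$ labels have $\|X\|\le v$. To see this, first list the cubes of side $2^J$ that meet $X$, each with the minimum of $k$ on it. Then descend through the scales. For an occupied cube of side $2^j$, record for each of its $2^d$ dyadic subcubes either that it is empty, or by how much the minimum of $k$ increases. The increase is less than $2^j$. The number of labels is therefore at most
\[
\big((2L+1)^{d+1}\big)^{v2^{-J/2}}\prod_{j=1}^J(2^j+1)^{2^dv2^{-j/2}}\le e^{C_0v}.
\]

A fixed set $X$ contains at least $3^{-d}N_j(X)$ points at mutual distances greater than $2^{j+1}$. For these points the events \eqref{sing} with $r=2^j$ are independent. By \eqref{hyp}, the probability that \eqref{sing} holds for $X$ is thus at most $\exp(-3^{-d}a\|X\|)$. Choose $a=3^d(2C_0+2)$, and sum over the ranges $2^i\delta\ell<\|X\|\le2^{i+1}\delta\ell$, $i\ge0$. We find that, outside an event of probability at most $e^{-\delta\ell}$, the peaks satisfy
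\begin{equation}\label{sparse}
\#X\le\|X\|\le\delta\ell .
\end{equation}
We assume \eqref{sparse} from now on.

\emph{Step 3: the forest of components.} A \emph{node} is a pair $(n,D)$, where $D$ is a finite connected component of $S_n$. Note that $D^+\subset\{|y|<L'\}$ and that $k>n$ on $D^+\setminus D$. If the component $D'$ of $S_{n+1}$ that contains $D$ is finite, we call $(n+1,D')$ the parent of $(n,D)$. This defines a finite forest, which is determined by the label. Let $W$ be the number of its nodes. We claim that
\begin{equation}\label{W}
W\ge\ell/6,\qquad\text{and hence}\quad\#X\le6\delta W\le W .
\end{equation}

Let $\pi_n$ be the number of integers in $[0,L')$ of the form $|y|$ with $y\in S_n$. The values of $|y|$ on a finite component form an interval. On the union of the infinite components they form a half-line. So if $S_n$ has $c_n$ finite components, then
\[
\pi_0\le\#X_0,\qquad\pi_{n+1}\le\pi_n+1+2c_n+\#X_{n+1}.
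\]
Let $n_1$ be the first $n$ for which the origin lies in an infinite component of $S_n$. Then $L'=\pi_{n_1}\le n_1+2W+\#X$. For $k(0)\le n<n_1$ the origin lies in a finite component, so $n_1\le k(0)+W$. Hence $3W\ge\ell-\lceil\sqrt L\rceil-\#X\ge\ell/2$, which is \eqref{W}.

\emph{Step 4: test points.} To each node $(n,D)$ we assign a \emph{test point} $y\in D$ such that
\begin{equation}\label{test}
k(y)\le n,\qquad k>n-2\nu\ \text{ on }\La_1(y).
\end{equation}
We proceed by induction on $n$. Let $\mathsf r(D)=\max_{y\in D}y_1$. If some $x\in X_n\cap D$ has $x_1=\mathsf r(D)$, we start at such an $x$. Otherwise there is a child $(n-1,D')$ with $\mathsf r(D')=\mathsf r(D)-1$, and we start at its test point. These choices are made by a fixed rule depending only on the label. In both cases the starting point lies in $D$ and has depth at most $n$.

If the current point $y$ violates \eqref{test}, take $y'\in\La_1(y)$ with $k(y')\le n-2\nu$, and apply \eqref{kcone} twice, starting from $y'$. All points so obtained have depth at most $n$, and so they lie in $D$. We \emph{move} to the last of them. A move has length at most $3$ and raises the first coordinate by at least $1$. As $D$ is finite, we arrive at a point satisfying \eqref{test}.

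Link each node to the child at whose test point it starts, if there is one. This divides the forest into paths. Along a path with $l$ nodes that starts at the peak $x$, the value of $\mathsf r$ grows from $x_1$ to $x_1+l-1$. So the path uses fewer than $l$ moves, and there are at most $W$ moves in all. List the moves node by node, with a separator after each node. This shows that, for a given label, there are at most
\begin{equation}\label{words}
(7^d+1)^{2W}
\end{equation}
possible families of test points.

\emph{Step 5: selecting nodes.} The \emph{weight} $w$ of a node $(n,D)$ is $\#(X\cap D)$ plus the number of its descendants, counting the node itself. It is larger than the sum of the weights of the children. We have
\[
D=(X_n\cap D)\cup\bigcup_{\text{children }D'}(D')^+ .
\]
By induction, each coordinate projection of $D$ has at most $2w-2$ points. Hence $\#D\le(2w)^d$.

A node is of \emph{class} $j$ if $2^j\le w<2^{j+1}$. It then has at most one child of class $j$, so the nodes of class $j$ form maximal \emph{chains} of successive parents. The last nodes of different chains of class $j$ have disjoint sets of descendants and disjoint, nonempty sets of peaks. By \eqref{W}, the number of these chains is at most
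\[
\min\{\#X,\,2^{-j}(W+\#X)\}\le W\min\{6\delta,2^{1-j}\}.
\]

From a chain of class $j$ with last node $(n^*,D^*)$ we select the nodes with
\[
n=n^*-j-s,\quad n^*-j-2s,\quad\dots
\]
A chain with $l$ nodes yields at least $l/s-(j+1)$ of them. By \eqref{delta}, the total number $N$ of selected nodes satisfies
\begin{equation}\label{N}
N\ge W/(2s).
\end{equation}
Order the selected nodes by increasing class, and within a class by increasing $n$, breaking ties by a fixed rule. Denote them by $(n_i,D_i)$ and their test points by $y_i$, $1\le i\le N$.

\emph{Step 6: each selected node yields an unlikely event.} Fix $i$. Let $j$ be the class of $(n_i,D_i)$, and let $(n^*,D^*)$ be the last node of its chain, so that $n^*\ge n_i+j+s$. Define
\[
U_i=\big\{z:\dist(z,Q(D^*))\le1\big\}\setminus\bigcup_{l>i}\hat Q_{y_l}.
\]
We claim that $\hat Q_{y_i}\subset U_i$ and that $\mathcal T(y_i,U_i)$ occurs.

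Only those $l>i$ with $\dist(y_l,D^*)\le2$ affect $U_i$. For them there are two cases.
\begin{itemize}
\item[(i)] $n_l\le n^*-2$. Then $\La_2(y_l)\subset S_{n^*}$, so $y_l\in D^*$, and $(n_l,D_l)$ is a descendant of $(n^*,D^*)$. Its class is therefore at most $j$, and it is at least $j$ because $l>i$. So this node belongs to the same chain, and $n_l=n_i+ts$ for an integer $t\ge1$. Each $t$ occurs at most once. By \eqref{test}, $k>n_i+2t$ on $\La_1(y_l)$.
\item[(ii)] $n_l\ge n^*-1$. By \eqref{test}, $k\ge n^*-2\nu\ge n_i+j+2$ on $\La_1(y_l)$.
\end{itemize}
Since $k(y_i)\le n_i$, in both cases $|y_l-y_i|\ge2$. Moreover $\La_1(y_i)\subset D^*$, because $n_i<n^*$. Hence $\hat Q_{y_i}\subset U_i$.

The set $\partial U_i$ is contained in $Q((D^*)^+)$, which has at most $(3b)^d2^{(j+2)d}$ sites. Each site of $\partial U_i$ lies either in a block indexed by $(D^*)^+\setminus D^*$, where $k>n^*\ge n_i+j+2$, or in $V_1(y_l)$ for some $l$ as in (i) or (ii). For large $b$ we have $e^{2\la}\ge2^d$, and so
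\[
\|u\|_{\partial U_i}^2\le(3b)^d\Big(2^{(j+2)d}e^{-2\la(n_i+j+2)}+\sum_{t\ge1}e^{-2\la(n_i+2t)}\Big)\le Cb^de^{-2\la(n_i+2)} .
\]
On the other hand $[u]_{y_i}>e^{-\la(n_i+1)}$. Since $\la\ge mb/4$, we get $[u]_{y_i}>b\|u\|_{\partial U_i}$ for large $b$. As $Au=0$ on $U_i$, the claim follows.

\emph{Step 7: summation.} Fix a label satisfying \eqref{sparse} and a family of test points, both arising from some $\om$ and $u$. They determine all $y_i$ and $U_i$. For $l>i$, the event $\mathcal T(y_i,U_i)$ does not depend on the cells contained in $\hat Q_{y_l}$. We integrate out the variables in $\hat Q_{y_N},\hat Q_{y_{N-1}},\dots,\hat Q_{y_1}$ in this order. Theorem \ref{Weg} and \eqref{N} give
\[
\PP\Big(\bigcap_{i=1}^N\mathcal T(y_i,U_i)\Big)\le b^{-N}\le b^{-W/(2s)} .
\]
Take $b_0$ so large that also $(7^d+1)^2b_0^{-1/(2s)}\le e^{-C_0-1}$. By \eqref{words} and \eqref{W}, each label then contributes at most $e^{-(C_0+1)\ell/6}$. There are at most $e^{C_0\delta\ell}$ labels with \eqref{sparse}, and $\delta\le1/6$, so together they contribute at most $e^{-\ell/6}\le e^{-\delta\ell}$. Adding the exceptional event of Step 2 completes the proof.
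\end{proof}

\subsection{Exponential estimates and elimination of the energy}

We now fix $b\ge b_0$ so large that Theorem \ref{ILS} applies and $mb\ge a$. From here on, constants $C$ may depend on this $b$.

\begin{thm}\label{fixed}
There are $\ep,c_1>0$ such that $\EE\,\Theta_L(x,E)\le Ce^{-c_1L}$ for all $x$ and $L$ and all $E\in I':=[0,2\ep]$.
\end{thm}

\begin{proof}
Put $\la(r)=\la_0(1+r^{-1/2})$ for $r\ge1$. We have $L\big(1-\la(L)/\la(\sqrt L)\big)\sim L^{3/4}$ as $L\to\infty$. Choose $L_0\ge L_1$ such that, for $L\ge L_0$, this quantity is at least $L^{2/3}$ and $2e^{-\delta L^{2/3}}\le e^{-a\sqrt L}$. Take $\ep\le1/(2b)$ as in Theorem \ref{ILS}, and let $E\in I'$. We claim that
\[
p(L,\la(L))\le e^{-a\sqrt L}\qquad\text{for all }L\ge1 .
\]
For $L\le L_0$ this follows from Theorem \ref{ILS}. Let $L>L_0$, and assume the claim at all smaller scales. Since $\la(\sqrt L)\le\la(r)$ for $r\le\sqrt L$, condition \eqref{hyp} holds with $\la=\la(\sqrt L)$. Theorem \ref{ind} with $\la'=\la(L)$ gives the claim at scale $L$.

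In particular \eqref{hyp} holds with $\la=\la_0$ for every $L$. One more application of Theorem \ref{ind}, with $\la'=\la_0/2$, gives $p(L,\la_0/2)\le2e^{-\delta L/2}$ for large $L$. Thus $\EE\,\Theta_L\le e^{-\la_0L/2}+2e^{-\delta L/2}$ for such $L$.
\end{proof}

The passage to all energies at once follows an idea of \cite{ETV11}, see also \cite{Ch14}. For $x,y\in\Z^d$ put
\[
\Psi(x,y)=\sup_{E\in I'}\Theta_L(x,E)\,\Theta_L(y,E),\qquad L=\lfloor|x-y|/3\rfloor .
\]

\begin{thm}\label{two}
There is $c_2>0$ such that $\EE\,\Psi(x,y)\le Ce^{-c_2|x-y|}$.
\end{thm}

\begin{proof}
We may assume that $L$ is large. Let $V=V_L(x)$ and $\eta=e^{-c_1L/3}$. By (A2), the ordered eigenvalues $\zeta_i(E)$ of $A_{V^\circ}(E)$ decrease in $E$ at rate at least $1/K$. Let $E_i\in I'$ minimize $|\zeta_i|$, so that $|\zeta_i(E)|\ge|E-E_i|/K$ on $I'$. There are at most $CL^d$ points $E_i$, and they are independent of the variables in $V_L(y)$.

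Suppose first that $E\in I'$ has distance at least $2\eta$ from all $E_i$. For $E'\in I'$ with $|E'-E|\le\eta^2$ we have $\|A_{V^\circ}(E')^{-1}\|\le K/\eta$. Apply Lemma \ref{shift} and average over these $E'$ to obtain
\[
\Theta_L(x,E)\le\eta^{-2}\int_{I'}\Theta_L(x,E')\,dE'+CL^d\eta .
\]
For all other $E\in I'$, Lemma \ref{shift} gives, with any $1\le r\le L$,
\[
\Theta_L(y,E)\le\Theta_r(y,E)\le\sum_i\Theta_r(y,E_i)+Ce^{Cr}\eta .
\]
Take $r=\lfloor\theta L\rfloor$, with $\theta>0$ so small that $e^{Cr}\le\eta^{-1/2}$. The two right-hand sides do not depend on $E$, and their sum bounds $\Psi(x,y)$. By Theorem \ref{fixed} and independence, this sum has expectation at most $CL^d(\eta^{1/2}+e^{-c_1r})$.
\end{proof}

\subsection{Proofs of the main theorems}\label{final}

We write $H$ for either $H(\om)$ or $h(\om)$, so that Theorem \ref{T4} is proved along with the others. The deduction from a two-box estimate is of the usual kind, cf.\ \cite{GK01}. Let $I=[0,\ep]$ and $\hat\chi_x=\sum_{z\in Q_x}\chi_z$.

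Let $H_n$ be the Dirichlet restriction of $H$ to $[-n,n]^d$. By monotone convergence of forms, $f(H_n)\to f(H)$ strongly for $f\in C_c(\R)$, where $f(H_n)$ is extended by zero. Let $\varphi_j$ be an orthonormal basis of real eigenfunctions of $H_n$ for its eigenvalues $E_j\in I'$, and let $u_j$ be their vertex values. A unit vector in the span of the $\varphi_j$ has form value at most $1$. By Sobolev's inequality on an edge, its vertex values are bounded by $C$; on the lattice this is trivial. Therefore
\begin{equation}\label{loc}
\sum_ju_j(z)^2\le C,\qquad\text{and also}\qquad\|\hat\chi_x\varphi_j\|\le C\max_{x'\in\La_1(x)}[u_j]_{x'} .
\end{equation}
For large $n$, the $u_j$ are solutions in any given cube.

\begin{proof}[Proof of Theorem \ref{T2}]
With $L=\lfloor|x-y|/3\rfloor$ and $n$ large, the Cauchy--Schwarz inequality and \eqref{loc} give
\[
\sum_j[u_j]_x[u_j]_y\le\Psi(x,y)\sum_j\|u_j\|_{V_L(x)}\|u_j\|_{V_L(y)}\le C(1+L)^d\,\Psi(x,y).
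\]
So if $f$ is continuous with compact support in $(-\infty,2\ep)$ and $|f|\le1$, then
\begin{equation}\label{corr}
\|\hat\chi_xf(H_n)\hat\chi_y\|_1\le C(1+|x-y|)^d\sum_{x'\in\La_1(x)}\ \sum_{y'\in\La_1(y)}\Psi(x',y').
\end{equation}
The trace norm is lower semicontinuous under strong convergence, so \eqref{corr} holds for $H$. If $f$ is Borel with $|f|\le1$, then $f(H)P_I$ is a strong limit of operators $f_k(H)$ with $f_k$ as above. Hence \eqref{corr} holds for $f(H)P_I$, with a right-hand side that does not depend on $f$. Theorem \ref{two} gives the first assertion for any $\gamma\le c_2/(2b)$. Summation over $z$ gives the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By Theorem \ref{T2}, almost surely
\[
\sum_z\sup_t\|\chi_ze^{-\ii tH}P_I\chi_{z'}\|<\infty\qquad\text{for all }z'.
\]
The RAGE theorem (see \cite{AW15}) shows that the range of each $P_I\chi_{z'}$ lies in the pure point subspace. These ranges span a dense subspace of the range of $P_I$.

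By Theorem \ref{two}, almost surely $\sum_ye^{c_2|x-y|/2}\Psi(x,y)<\infty$ for all $x$. Let $\varphi$ be an eigenfunction with eigenvalue in $I$, which we may take to be real. Its vertex values $u$ are bounded, and $[u]_x>0$ for some $x$. Since
\[
[u]_x[u]_y\le\Psi(x,y)\|u\|_\infty^2 ,
\]
we obtain $[u]_y\le C_\varphi e^{-c_2|y|/2}$. This is the asserted decay.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $E\in I$ and $0<\eta<\ep$. Let $0\le f\le1$ be continuous, equal to $1$ on $[E-\eta/2,E+\eta/2]$, and zero outside $[E-\eta,E+\eta]$. By \eqref{loc} and Lemma \ref{shift}, for $L\ge1$ and large $n$,
\begin{align*}
\tr\big(\chi_0f(H_n)\chi_0\big)&\le C\sum_{x\in\La_1(0)}\ \sum_{j:|E_j-E|\le\eta}[u_j]_x^2\\
&\le CL^d\sum_{x\in\La_1(0)}\big(\Theta_L(x,E)+e^{CL}\eta\big).
\end{align*}
Let $n\to\infty$ and take expectations. Theorem \ref{fixed} yields
\[
\mathcal N\big([E-\eta/2,E+\eta/2]\big)\le CL^d\big(e^{-c_1L}+e^{CL}\eta\big).
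\]
Taking $L=\lceil\theta\log(1/\eta)\rceil$ with a small constant $\theta>0$ proves the theorem.
\end{proof}

\end{document}
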